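\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\BL}{\mathrm{BL}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Sharp Quantitative Stability for the Brascamp--Lieb Inequalities}
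\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Some Brascamp--Lieb inequalities have only Gaussian maximizers, some have an infinite-dimensional family of maximizers, and some, like Young's inequality on the Heisenberg group, have none. We prove that whenever maximizers exist, the deficit is comparable to the squared Hellinger distance from the set of maximizers. Without assuming that they exist, we determine exactly when near-maximizers must be close to Gaussians, and show that the rate is then quadratic as well. There is no restriction on the exponents, and the constants do not change when each real variable is replaced by a variable in $\R^d$.
\end{abstract}

\maketitle

\section{Introduction}

Given Euclidean spaces $H,H_1,\dots,H_m$, linear surjections $B_j:H\to H_j$, and exponents $c_j>0$, consider the form
\begin{equation*}
\Lambda(\ff):=\int_H\prod_{j=1}^m f_j(B_jx)^{c_j}\,dx .
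\end{equation*}
Throughout, $\ff=(f_1,\dots,f_m)$ is an \emph{input}, meaning that each $f_j$ is a probability density on $H_j$. The collection $\bB=(B_j,c_j)_{j=1}^m$ is called a \emph{datum}, and its Brascamp--Lieb inequality is
\begin{equation}\label{eq:BL}
\Lambda(\ff)\le\BL(\bB),
\end{equation}
with $\BL(\bB)$ the optimal constant. We only consider data for which $\BL(\bB)<\infty$. Setting $p_j=1/c_j$ and $F_j=f_j^{c_j}$ turns \eqref{eq:BL} into a multilinear estimate on $\prod_jL^{p_j}$. The inequalities of H\"older, Young, and Loomis--Whitney are special cases, and Nelson's hypercontractive inequality results from fixing some of the functions to be Gaussian.

Beckner \cite{Beckner} and Brascamp and Lieb \cite{BL} found the optimal constant in Young's inequality, and Lieb \cite{Lieb} showed that $\BL(\bB)$ can always be computed from Gaussians. Bennett, Carbery, Christ, and Tao \cite{BCCT} determined when it is finite and when it is attained. Valdimarsson \cite{Vald} found all maximizers, following earlier work in \cite{Barthe,CLL}. The next question is how much the \emph{deficit}
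\begin{equation*}
\delta(\ff):=1-\Lambda(\ff)/\BL(\bB)
\end{equation*}
reveals about $\ff$. For Young's inequality, Christ gave a qualitative answer in \cite{ChristNear} and the following quantitative one in \cite{ChristSY}.

\begin{theorem}[Christ]\label{thm:Christ}
Fix $d\ge1$ and $p_1,p_2,p_3\in(1,2)$ with $\sum_jp_j^{-1}=2$, and let $A$ be the optimal constant in Young's inequality on $\R^d$. For some $c>0$, all functions with $\|F_j\|_{p_j}=1$ satisfy
\begin{equation*}
\Big|\iint F_1(x)F_2(y)F_3(x+y)\,dx\,dy\Big|\le A-c\inf_{G}\max_j\|F_j-G_j\|_{p_j}^2,
\end{equation*}
where $G$ ranges over the normalized maximizing triples.
\end{theorem}

On the Heisenberg group, Young's inequality has no maximizers. Building on \cite{ChristHeis}, O'Neill \cite{ONeill} proved that a triple with deficit $\delta$ is nevertheless within $O(\sqrt\delta)$ of a nearly maximizing triple of Gaussians. We will prove theorems of both kinds for general Brascamp--Lieb data.

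One must first choose a distance, since Theorem \ref{thm:Christ} fails as soon as some $p_j>2$ \cite{ChristSY}. We use the Hellinger distance:
\begin{equation*}
\h(f,g):=\|\sqrt f-\sqrt g\|_{L^2},\qquad \dist(\ff,\bg)^2:=\sum_jc_j\h(f_j,g_j)^2 .
\end{equation*}
Estimates in $L^{p_j}$, with the optimal powers, will follow in Section \ref{sec:variants}.

Let $\bB^{(d)}$ be the datum with maps $B_j\otimes I_d:H\otimes\R^d\to H_j\otimes\R^d$ and the same exponents. For instance, this operation turns convolution on $\R$ into convolution on $\R^d$. Let $\cE_d$ be the set of maximizing inputs for $\bB^{(d)}$. Let $\cG_d$ be the set of \emph{Gaussian inputs}, those in which each $f_j$ is a Gaussian density with arbitrary mean and covariance.

\begin{theorem}\label{thm:main}
Let $\bB$ be any datum which has a maximizer. There is a constant $C=C(\bB)$ such that for every $d\ge1$ and every input $\ff$ for $\bB^{(d)}$,
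\begin{equation*}
C^{-1}\dist(\ff,\cE_d)^2\le\delta(\ff)\le C\dist(\ff,\cE_d)^2 .
\end{equation*}
\end{theorem}

Since the estimate is two-sided, the power $2$ cannot be improved. The set $\cE_d$ may be infinite-dimensional, as it is for the Loomis--Whitney inequality.

Our second theorem does not assume that maximizers exist, and it requires some terminology from \cite{BCCT}. A subspace $V\subset H$ is \emph{critical} if $\dim V=\sum_jc_j\dim B_jV$. We count $0$ and $H$ as critical, and a datum with no other critical subspaces is \emph{simple}. A \emph{composition series} is a maximal chain $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_\ell=H$ of critical subspaces.

\begin{theorem}\label{thm:gauss}
Let $\bB$ be any datum, and fix a composition series. The following are equivalent.
\begin{enumerate}
\item[(i)] None of the quotients $V_i/V_{i-1}$ has dimension one.
\item[(ii)] For inputs of $\bB$, $\dist(\ff,\cG_1)\to0$ as $\delta(\ff)\to0$.
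\item[(iii)] There is a constant $C=C(\bB)$ such that for every $d\ge1$ and every input $\ff$ for $\bB^{(d)}$,
\begin{equation*}
C^{-1}\delta(\ff)\le\inf_{\bg\in\cG_d}\big[\dist(\ff,\bg)^2+\delta(\bg)\big]\le C\delta(\ff).
\end{equation*}
\end{enumerate}
\end{theorem}

As an example, take
\begin{equation*}
\Lambda(\ff)=\iint_{\R^2\times\R^2}\big[f_1(x)f_2(y)f_3(x+y)f_4(x+Jy)\big]^{1/2}dx\,dy,\qquad J=\begin{pmatrix}2&1\\0&2\end{pmatrix}.
\end{equation*}
The plane $V_1=\R e_1\times\R e_1$ gives a composition series satisfying (i). Because $J$ is not diagonalizable, the datum does not split along $V_1$, and so by \cite{BCCT} it has no maximizer. This is the situation met on the Heisenberg group. The term $\delta(\bg)$, an explicit function of the means and covariances, plays the role of the diffuseness condition in \cite{ONeill}.

If a datum has no maximizer and also violates (i), we still obtain a two-sided quadratic estimate for the deficit (Theorem \ref{thm:all}). In that case it describes the slices of $\ff$ along a composition series, and we do not obtain a single global model for $\ff$. We also treat only nonnegative functions, whereas \cite{ChristSY,ONeill} control complex phases as well.

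The earlier quantitative results known to us concern special data or restricted exponents. Besides those above, they include the work of Ellis, Friedgut, Kindler, and Yehudayoff \cite{EFKY} on Loomis--Whitney inequalities for sets, and that of Eldan and Mikulincer \cite{EM} on the Shannon--Stam inequality for log-concave measures. For exponents $p_j<2$, the Fourier duality of Bennett and Jeong \cite{BJ} allows one to apply the sharpened Hausdorff--Young inequality of \cite{ChristHY}; we understand that Bennett and Christ have pursued this route. For the optimal constants in Young's inequality on general groups, see \cite{WY}.

We use the expansion method of Bianchi and Egnell \cite{BE}, together with Christ's separation of a perturbation into small and large values \cite{ChristHY,ChristSY}. The idea of replacing compactness by a continuous flow is taken from Christ \cite{ChristRS} and from Dolbeault, Esteban, Figalli, Frank, and Loss \cite{DEFFL}. What allows us to treat general data is a single spectral gap, for an operator on tensors of order three. It controls both the second variation and the interactions among large values. It fails exactly when a copy of H\"older's inequality splits off, and under (i) it persists along degenerating sequences of Gaussians.

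Section \ref{sec:reduce} reduces the problem to small perturbations, and Section \ref{sec:gap} establishes the gap. The expansion is carried out in Section \ref{sec:expand}. Theorems \ref{thm:main} and \ref{thm:gauss} are proved in Sections \ref{sec:max} and \ref{sec:nomax}. Section \ref{sec:variants} contains versions for arbitrary data, for $L^p$ norms, and for entropy.

\section{Reduction to Small Perturbations}\label{sec:reduce}

Two data are \emph{equivalent} if they differ by invertible linear changes of variable in $H$ and the $H_j$. Such changes preserve $\delta$ and $\dist$. A datum is \emph{geometric} if each $B_j$ is the orthogonal projection $P_j$ onto a subspace $H_j\subset H$ and $\sum_jc_jP_j=I$. We allow $H_j=0$, in which case $f_j=1$. We rely on the following known results.

\begin{theorem}\label{thm:known}
Let $\bB$ be a datum with $\BL(\bB)<\infty$.
\begin{enumerate}
\item[(a)] \cite{Lieb} The infimum of $\delta$ over Gaussian inputs is $0$.
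\item[(b)] \cite{BCCT} $H$ is critical. If $V$ is critical, then $\BL(\bB)$ is the product of the constants for the restricted datum $V\to B_jV$ and the quotient datum $H/V\to H_j/B_jV$.
\item[(c)] \cite{BCCT} A simple datum has a maximizer, and a datum with a maximizer is equivalent to a geometric datum.
\item[(d)] \cite{Ball,Barthe} A geometric datum has $\BL(\bB)=1$.
\end{enumerate}
\end{theorem}

By Fubini's theorem, $\BL(\bB^{(d)})=\BL(\bB)^d$, so these facts apply to $\bB^{(d)}$ too. We will freely use that $\h$ does not increase under pushforward and that $\h^2$ is subadditive over product densities. Also, $\h(f,g)^2$ is bounded by each of $2$, $\|f-g\|_1$, and the relative entropy $D(f\|g)$.

The \emph{dilate} $\bg^t$ of an input is its pushforward under multiplication by $t>0$. Since $H$ is critical, $\delta(\bg^t)=\delta(\bg)$.

\begin{proposition}\label{prop:reduce}
Let $\cM$ be a dilation-invariant set of inputs with $\inf_\cM\delta=0$. Suppose that $\delta(\ff)\ge c\dist(\ff,\cM)^2$ whenever $\dist(\ff,\cM)\le\epsilon_0$. Then every input satisfies
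\begin{equation*}
\delta(\ff)\ge c\min\{\dist(\ff,\cM)^2,\epsilon_0^2\}.
\end{equation*}
\end{proposition}

\begin{proof}
We recall an argument of Ball. For any two inputs, applying \eqref{eq:BL} in $x$ gives
\begin{equation*}
\Lambda(\ff)\Lambda(\bg)=\iint\prod_j\big[f_j(B_jx)g_j(B_jz-B_jx)\big]^{c_j}dx\,dz\le\BL(\bB)\Lambda(\ff*\bg).
\end{equation*}
Hence $\delta(\ff*\bg)\le\delta(\ff)+\delta(\bg)$.

Let $\dist(\ff,\cM)>\epsilon_0$ and $\bg\in\cM$. The path $t\mapsto\ff*\bg^t$ is continuous in $L^1$ and tends to $\ff$ as $t\to0$. As $t\to\infty$, $\|f_j*g_j^t-g_j^t\|_1\to0$. Therefore $\dist(\ff*\bg^t,\cM)=\epsilon_0$ for some $t$, and $c\epsilon_0^2\le\delta(\ff)+\delta(\bg)$. Take the infimum over $\bg$.
\end{proof}

As $\dist^2\le2\sum_jc_j$, the minimum may be dropped at the cost of changing $c$.

To an input with $\delta(\ff)<1$ we attach the probability density
\begin{equation*}
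\nu_\ff(x):=\Lambda(\ff)^{-1}\prod_jf_j(B_jx)^{c_j}.
\end{equation*}
The next lemma supplies the upper bounds for $\delta(\ff)$ in all our theorems.

\begin{lemma}\label{lem:basic}
There is a constant $C$, depending only on the exponents, such that:
\begin{enumerate}
\item[(a)] If $\delta(\ff)\le1/2$, then $\h(B_{j*}\nu_\ff,f_j)^2\le C\delta(\ff)$ for each $j$.
\item[(b)] Any two inputs satisfy $\delta(\bg)\le C\big(\delta(\ff)+\dist(\ff,\bg)^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\delta=\delta(\ff)\le1/2$ in both parts. Let $\nu_j=B_{j*}\nu_\ff$ and let $\phi$ be a bounded function on $H_j$. Applying \eqref{eq:BL} with $f_j$ replaced by a multiple of $e^\phi f_j$ gives $\int e^{c_j\phi}\nu_j\le(1-\delta)^{-1}(\int e^\phi f_j)^{c_j}$. By Jensen's inequality,
\begin{equation}\label{eq:DV}
\int\phi\,\nu_j\le\log\int e^\phi f_j+2\delta/c_j .
\end{equation}
The variational formula for relative entropy gives $D(\nu_j\|f_j)\le2\delta/c_j$, proving (a).

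For (b), define $\tau_j=\min\{g_j/f_j-1,1\}$ on $\{f_j>0\}$. Since $|\tau_j|\le1$, Taylor's theorem gives
\begin{equation*}
\prod_j(g_j/f_j)^{c_j}\ge\prod_j(1+\tau_j)^{c_j}\ge1-\sum_j\phi_j,\qquad\phi_j:=C\tau_j^2-c_j\tau_j .
\end{equation*}
Put $s_j=\sqrt{g_j/f_j}-1$ and $\h_j=\h(f_j,g_j)$. Then $|\tau_j|\le3|s_j|$ and $\tau_j\ge2s_j-s_j^2$, while $\int2s_jf_j=-\h_j^2$ and $\int s_j^2f_j\le\h_j^2$. It follows that $\int e^{\phi_j}f_j\le1+C\h_j^2$. By \eqref{eq:DV}, $\int\phi_j\nu_j\le C(\delta+\h_j^2)$. The claim follows because $\Lambda(\bg)\ge\Lambda(\ff)(1-\sum_j\int\phi_j\nu_j)$.
\end{proof}

Finally, we record how the deficit decomposes along a critical subspace $V$. Identify $H/V$ with $V^\perp$ and $H_j/B_jV$ with $(B_jV)^\perp$, and write
\begin{equation*}
B_j(v,w)=(B_jv+N_jw,\bar B_jw),\qquad f_j(v,y)=\bar f_j(y)F_j(v\,|\,y),
\end{equation*}
where $\bar f_j$ is the marginal and each $F_j(\cdot\,|\,y)$ is a probability density. Then $\bar\ff$ is an input for the quotient datum. The \emph{slices} $f_j^w:=F_j(\cdot+N_jw\,|\,\bar B_jw)$ form an input $\ff^w$ for the restricted datum. If $\delta(\ff)<1$, then Fubini's theorem and Theorem \ref{thm:known}(b) give
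\begin{equation}\label{eq:fubini}
1-\delta(\ff)=\big(1-\delta(\bar\ff)\big)\int\big(1-\delta(\ff^w)\big)\,\nu_{\bar\ff}(w)\,dw .
\end{equation}
In particular, both $\delta(\bar\ff)$ and the average of $\delta(\ff^w)$ are at most $\delta(\ff)$. The same computation shows that the marginal of $\nu_\ff$ on $H/V$ is proportional to $(1-\delta(\ff^w))\nu_{\bar\ff}(w)$.

\section{Gaussian Inputs and the Spectral Gap}\label{sec:gap}

Let $\bg$ be a Gaussian input, and let $A_j$ be the inverse covariance of $g_j$. Then $\nu_\bg$ is Gaussian with inverse covariance $M=\sum_jc_jB_j^*A_jB_j$. Equip $H$ with the inner product $M$, and let $Q_j=Q_j(\bg)$ be the orthogonal projection whose kernel is $\ker B_j$. For a geometric datum and standard Gaussians, $Q_j=P_j$.

We need two standard facts about Gaussian measures \cite[Chapters 4 and 5]{Janson}. First, $L^2(\nu_\bg)$ is the orthogonal sum of the spaces of Hermite polynomials of degree $N$, which are identified with symmetric tensors of order $N$. Conditional expectation given $B_jx$ acts on the $N$th space as $Q_j^{\otimes N}$. Second, in every dimension, polynomials of degree at most two satisfy
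\begin{equation}\label{eq:hyper}
\|p\|_{q}\le(q-1)\|p\|_2\qquad(q\ge2).
\end{equation}

The gap condition we are looking for is
\begin{equation}\label{eq:gap}
\Big\|\sum_jc_jQ_j\otimes Q_j\otimes Q_j\Big\|\le1-\kappa .
\end{equation}
We impose it on all tensors, symmetric or not, so that it is unaffected by replacing $Q_j$ with $Q_j\otimes I_d$. For $S\subset\{1,\dots,m\}$, write $\sigma_S=\sum_{j\in S}c_j$.

\begin{lemma}\label{lem:gap}
Let $(P_j,c_j)$ be a geometric datum.
\begin{enumerate}
\item[(a)] The $P_j$ satisfy \eqref{eq:gap} for some $\kappa>0$ if and only if they have no common eigenvector.
\item[(b)] An operator $A$ satisfies $\sum_jc_jP_jAP_j=A$ if and only if it commutes with every $P_j$.
\end{enumerate}
Moreover, any orthogonal projections satisfying \eqref{eq:gap} also satisfy
\begin{equation}\label{eq:subset}
\sum_{j\in S}c_jQ_j\le(1-\kappa)^{1/3}I\qquad\text{whenever }\sigma_S=1 .
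\end{equation}
\end{lemma}

\begin{proof}
If $v$ is a common eigenvector, then $\sum_jc_jP_j^{\otimes3}$ fixes $v^{\otimes3}$. Conversely, let $P_j^{[k]}$ denote $P_j$ acting in the $k$th factor. For any tensor $T$ and $k=1,2,3$,
\begin{equation*}
\sum_jc_j\|P_j^{\otimes3}T\|^2\le\sum_jc_j\|P_j^{[k]}T\|^2=\|T\|^2 .
\end{equation*}
If there is no gap, equality holds for some $T\neq0$. Then $P_j^{[1]}T=P_j^{[2]}T=P_j^{[3]}T$ for all $j$. Operators acting in different factors commute, so
\begin{equation*}
P_i^{[1]}P_j^{[1]}T=P_j^{[2]}P_i^{[1]}T=P_i^{[3]}P_j^{[2]}T=P_j^{[1]}P_i^{[3]}T=P_j^{[1]}P_i^{[1]}T .
\end{equation*}
Regard $T$ as a map from the last two factors into the first. Its range is invariant under each $P_j$ because $P_j^{[1]}T=P_j^{[2]}T$, and we have just seen that the $P_j$ commute on this range. Hence they have a common eigenvector. This proves (a).

In (b), the same comparison of norms with two factors gives $P_jA=P_jAP_j=AP_j$, and the converse is clear. Finally, if $|v|=1$ and $\sigma_S=1$, then Jensen's inequality and \eqref{eq:gap}, tested on $v^{\otimes3}$, give $(\sum_{S}c_j|Q_jv|^2)^3\le\sum_Sc_j|Q_jv|^6\le1-\kappa$.
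\end{proof}

We will also need to compare nearby Gaussians without introducing dimensional constants.

\begin{lemma}\label{lem:gaussian}
Let $g$ be the standard Gaussian density on $\R^n$, and let $g'$ be Gaussian with mean $z$ and covariance $\Sigma$. With absolute implied constants,
\begin{equation}\label{eq:hgauss}
\h(g,g')^2\asymp\min\{1,|z|^2+\|\Sigma-I\|_{HS}^2\}.
\end{equation}
For each $q\in[2,\infty)$ there are $\epsilon_q,C_q>0$, independent of $n$, such that if $\h(g,g')\le\epsilon\le\epsilon_q$, then
\begin{equation*}
g'/g=1+p+R,\qquad\|p\|_{L^q(g)}\le C_q\epsilon,\qquad\|R\|_{L^q(g)}\le C_q\epsilon^2,
\end{equation*}
where $p$ is a polynomial of degree at most two and $\int pg=0$.
\end{lemma}

\begin{proof}
We may assume $\Sigma$ is diagonal with entries $s_i$. Then \eqref{eq:hgauss} follows from
\begin{equation*}
1-\tfrac12\h(g,g')^2=\prod_i\Big(\frac{2\sqrt{s_i}}{1+s_i}\Big)^{1/2}e^{-z_i^2/(4+4s_i)} .
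\end{equation*}
The polynomial $\xi=\log(g'/g)$ has mean $-\frac12\sum_i(s_i^{-1}-1+\log s_i+z_i^2/s_i)=O(\epsilon^2)$ and variance $\sum_i(\frac12(s_i^{-1}-1)^2+z_i^2/s_i^2)=O(\epsilon^2)$ under $g$. By \eqref{eq:hyper}, $\|\xi^k/k!\|_q\le(Cq\epsilon)^k$. Take $p=\xi-\int\xi g$ and sum the exponential series.
\end{proof}

By affine invariance, the last assertion holds for any two Gaussians.

\section{Expansion About a Gaussian Input}\label{sec:expand}

Consider a geometric datum, and a Gaussian density $\gamma$ on $H$ whose covariance $\Sigma$ commutes with every $P_j$. We call such a $\gamma$ \emph{compatible}. Its marginals $\gamma_j=P_{j*}\gamma$ satisfy
\begin{equation}\label{eq:compatible}
\prod_j\gamma_j(P_jx)^{c_j}=\gamma(x),
\end{equation}
since $\sum_jc_jP_j\Sigma^{-1}=\Sigma^{-1}$ and $\sum_jc_j\tr(P_j\log2\pi\Sigma)=\tr\log2\pi\Sigma$. So they form a maximizer.

The goal of this section is a local estimate, which we prove in two settings at once.

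\begin{proposition}\label{prop:local}
Given exponents $c_j$ and $\kappa\in(0,1)$, there exist $c,\epsilon_0>0$ such that the following holds for every datum with these exponents. Let $\bg$ be a Gaussian input satisfying \eqref{eq:gap}, and let $\ff$ be an input with $\epsilon:=\dist(\ff,\bg)\le\epsilon_0$. Assume one of the following.
\begin{enumerate}
\item[(A)] $\bg$ is nearest to $\ff$ among all Gaussian inputs.
\item[(B)] The datum is geometric, $\sum_jc_jP_j\otimes P_j$ has no eigenvalue in $(1-\kappa,1)$, the $g_j$ are standard Gaussians, and $\bg$ is nearest to $\ff$ among the tuples of marginals of compatible Gaussians.
\end{enumerate}
Then $\delta(\ff)\ge c\epsilon^2$.
\end{proposition}

We first set up the expansion. We may assume $\delta(\ff)\le\epsilon^2$. Let $\nu=\nu_\bg$ and $\nu_j=B_{j*}\nu$. By Lemma \ref{lem:basic}, $\delta(\bg)=O(\epsilon^2)$ and $\h(\nu_j,g_j)=O(\epsilon)$, so Lemma \ref{lem:gaussian} applies to $\nu_j/g_j$ and to $g_j/\nu_j$. In case (B), $\nu_j=g_j$.

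Functions on $H_j$ will be regarded as functions on $H$ through $B_j$. We write $\E_\nu$ for integration against $\nu$. For a function on $H_j$, the symbols $\E_g$ and $\|\cdot\|_q$ refer to the density $g_j$. Define $\phi_j\ge-1$ by $f_j=(1+\phi_j)^2g_j$. Then
\begin{equation}\label{eq:setup}
\sum_jc_j\|\phi_j\|_2^2=\epsilon^2,\qquad2\E_g\phi_j=-\|\phi_j\|_2^2,\qquad1-\delta(\ff)\le\E_\nu\prod_j(1+\phi_j)^{2c_j}.
\end{equation}

If the $p_j$ are polynomials of degree at most two, the densities proportional to $e^{sp_j}g_j$ are Gaussian for small $s$. When they lie in the class over which $\bg$ minimizes the distance, differentiation at $s=0$ gives the orthogonality condition
\begin{equation}\label{eq:orth}
\sum_jc_j\E_g\big[\phi_j\,(p_j-\E_gp_j)\big]=0 .
\end{equation}

Let $\lambda=(1-\kappa)^{1/3}$. Fix $r\in(1/2,1)$ such that $r\ge\lambda$, and $r\ge\sigma_S$ whenever $\sigma_S<1$. Let $\theta\in(0,1/2)$ be a parameter to be chosen at the end. By the pigeonhole principle, there is a threshold $\eta=\theta^k$ with $1\le k\le\lceil\theta^{-2}\rceil$ such that
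\begin{equation}\label{eq:pigeon}
\sum_jc_j\E_g\big[\phi_j^2\one_{\{\theta\eta<|\phi_j|\le\eta\}}\big]\le\theta^2\epsilon^2 .
\end{equation}
Separate the small and large values by setting
\begin{equation*}
a_j=\phi_j\one_{\{|\phi_j|\le\eta\}},\qquad b_j=\phi_j-a_j,\qquad\beta_j=\min\{b_j^2,|b_j|^{2r}\}.
\end{equation*}
Constants $C$ depend only on $\kappa$ and the exponents, and constants $C_\theta$ may depend on $\theta$ too. We write $o(\epsilon^2)$ for a quantity bounded by $C_\theta\epsilon^{2+\alpha}$ for a fixed $\alpha>0$. Since $|b_j|>\eta$ wherever $b_j\ne0$,
\begin{equation}\label{eq:bsmall}
\|b_j\|_{3/2}\le C_\theta\epsilon^{4/3}.
\end{equation}

The first of our three lemmas shows that the difference between $\nu_j$ and $g_j$ is harmless.

\begin{lemma}\label{lem:transfer}
We have $\E_\nu F=\E_gF+o(\epsilon^2)$ when $F=a_j$, and also when $F$ is a function on $H_j$ with $|F|\le C_\theta|\phi_j|^{2r}$.
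\end{lemma}

\begin{proof}
Only case (A) needs proof. If $|F|\le C_\theta|\phi_j|^{2r}$, the difference is at most
\begin{equation*}
\|\nu_j/g_j-1\|_{1/(1-r)}\|F\|_{1/r}\le C_\theta\epsilon^{1+2r}.
\end{equation*}
For $F=a_j$, write $\nu_j/g_j=1+p+R$ as in Lemma \ref{lem:gaussian}. Then $\E_g[a_jR]=O(\epsilon^3)$. In case (A), \eqref{eq:orth} holds for each index separately, so $\E_g[a_jp]=-\E_g[b_jp]$. By \eqref{eq:bsmall}, this is at most $\|b_j\|_{3/2}\|p\|_3\le C_\theta\epsilon^{7/3}$ in absolute value.
\end{proof}

\begin{lemma}\label{lem:quadratic}
$\E_\nu\big(\sum_jc_ja_j\big)^2\le(1-\kappa)\sum_jc_j\|a_j\|_2^2+o(\epsilon^2)$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be conditional expectation given $B_jx$ in $L^2(\nu)$, and put $L=\sum_jc_j\Pi_j$ and $u=\sum_jc_ja_j$. In case (A), let $\cK$ be the space of polynomials of degree at most two. In case (B), let $\cK$ be spanned by the affine functions and the forms $\langle Ax,x\rangle$ with $A$ symmetric and commuting with every $P_j$.

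We have $L\le1-\kappa$ on $\cK^\perp$. In degrees $N\ge3$ this follows from \eqref{eq:gap}, as $Q_j^{\otimes N}\le Q_j^{\otimes3}\otimes I$. In degree two it is needed only in case (B), where it follows from the hypothesis and Lemma \ref{lem:gap}(b). So for a unit vector $v\in\cK^\perp$,
\begin{equation*}
(\E_\nu[uv])^2=\Big(\sum_jc_j\E_\nu[a_j\Pi_jv]\Big)^2\le\E_\nu[vLv]\sum_jc_j\E_\nu a_j^2\le(1-\kappa)\sum_jc_j\|a_j\|_2^2+o(\epsilon^2),
\end{equation*}
where we applied Lemma \ref{lem:transfer} to $a_j^2$.

Now let $p\in\cK$ be a unit vector. Then $p_j=\Pi_jp$ is a polynomial of degree at most two, and $\|p_j\|_4\le C$ by \eqref{eq:hyper} and Lemma \ref{lem:gaussian}. These polynomials satisfy \eqref{eq:orth}. Indeed, in case (B) the Gaussian proportional to $e^{sp}\nu$ is compatible, and its marginals are proportional to $e^{sp_j}g_j$. Since $\E_g\phi_j=O(\epsilon^2)$, we get $\sum_jc_j\E_g[\phi_jp_j]=O(\epsilon^2)$. Furthermore,
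\begin{equation*}
\big|\E_\nu[a_jp_j]-\E_g[\phi_jp_j]\big|\le\|a_j\|_2\|p_j\|_4\|\nu_j/g_j-1\|_4+\|b_j\|_{3/2}\|p_j\|_3\le C_\theta\epsilon^{4/3}.
\end{equation*}
Thus $|\E_\nu[up]|\le C_\theta\epsilon^{4/3}$, and the projection of $u$ onto $\cK$ has squared norm $o(\epsilon^2)$.
\end{proof}

The last lemma says that large values of total weight at least one rarely occur together.

\begin{lemma}\label{lem:large}
If $\sigma_S\ge1$, then $\E_\nu\prod_{j\in S}|b_j|^{2c_j}=o(\epsilon^2)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:BL} to multiples of $b_j^2g_j$ for $j\in S$ and to $g_j$ for $j\notin S$. This gives the bound $(1-\delta(\bg))^{-1}\prod_S\|b_j\|_2^{2c_j}\le C\epsilon^{2\sigma_S}$, which suffices if $\sigma_S>1$.

If $\sigma_S=1$, then $\sum_S(c_j/\lambda)Q_j\le I$ by \eqref{eq:subset}. Adding multiples of rank-one projections completes this family to a geometric datum. Apply Theorem \ref{thm:known}(d) with Gaussians in the added positions to obtain
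\begin{equation*}
\E_\nu\prod_{j\in S}|b_j|^{2c_j}\le\prod_{j\in S}\big(\E_\nu|b_j|^{2\lambda}\big)^{c_j/\lambda}.
\end{equation*}
Since $\lambda\le r$, we have $|b_j|^{2\lambda}\le C_\theta\beta_j$. By Lemma \ref{lem:transfer}, $\E_\nu\beta_j\le C_\theta\epsilon^2$. So the product is at most $C_\theta\epsilon^{2/\lambda}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Write $\prod_j(1+\phi_j)^{2c_j}=G_aG_b$, where $G_a=\prod_j(1+a_j)^{2c_j}$ and $G_b=\prod_j(1+b_j)^{2c_j}$. As $|a_j|\le\theta$, Taylor's theorem gives
\begin{equation}\label{eq:Ga}
G_a\le1+2\sum_jc_ja_j+2\Big(\sum_jc_ja_j\Big)^2-\sum_jc_ja_j^2+C\theta\sum_ja_j^2 .
\end{equation}
For the large values we use $\psi(b)=((1+b)^{2r}-1)/r$. The weighted arithmetic-geometric mean inequality gives $(1+b)^{2r}\le(2r-1)(1+b)^2+(2-2r)(1+b)$, that is,
\begin{equation}\label{eq:psi}
\psi(b)\le2b+(2-r^{-1})b^2\qquad(b\ge-1).
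\end{equation}

We claim that at every point of $H$,
\begin{multline}\label{eq:pointwise}
G_aG_b\le G_a+\sum_jc_j\psi(b_j)+C\theta\sum_j\beta_j+C\theta^{-1}\sum_ja_j^2\one_{\{|a_j|>\theta\eta\}}\\
+C_\theta\sum_{S:\,\sigma_S\ge1}\ \prod_{j\in S}|b_j|^{2c_j}.
\end{multline}
Fix a point and let $S=\{j:b_j\ne0\}$. If $\sigma_S\ge1$, then $1+G_aG_b\le C_\theta\prod_S|b_j|^{2c_j}$. Since $\psi\ge-2$, the claim follows.

If $\sigma_S<1$, the weights $c_j/r$ for $j\in S$ have sum at most one. The arithmetic-geometric mean inequality then gives $G_b-1\le\sum_jc_j\psi(b_j)$. Also $1-G_b\le C\sum_j|b_j|$. Hence
\begin{equation*}
|(G_a-1)(G_b-1)|\le C\sum_{i,j}|a_i|\max\{|b_j|,|b_j|^{2r}\}.
\end{equation*}
A term of this sum is at most $\theta\beta_j$ if $|b_j|>1$ or $|a_i|\le\theta\eta$. Otherwise it is at most $\theta\beta_j+\theta^{-1}a_i^2$. As $G_aG_b=G_a+(G_b-1)+(G_a-1)(G_b-1)$, this proves \eqref{eq:pointwise}.

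Insert \eqref{eq:Ga} into \eqref{eq:pointwise} and integrate against $\nu$. Lemmas \ref{lem:quadratic} and \ref{lem:large} handle the terms which involve several indices. In each of the others, Lemma \ref{lem:transfer} lets us replace $\E_\nu$ by $\E_g$, after which we apply \eqref{eq:psi} and \eqref{eq:pigeon}. Write $\|a\|^2=\sum_jc_j\|a_j\|_2^2$ and $\|b\|^2=\sum_jc_j\|b_j\|_2^2$, so that $\|a\|^2+\|b\|^2=\epsilon^2$. Using \eqref{eq:setup}, we find
\begin{align*}
1-\delta(\ff)&\le1+2\sum_jc_j\E_g\phi_j+(1-2\kappa)\|a\|^2+(2-r^{-1})\|b\|^2+C\theta\epsilon^2+o(\epsilon^2)\\
&=1-2\kappa\|a\|^2-(r^{-1}-1)\|b\|^2+C\theta\epsilon^2+o(\epsilon^2).
\end{align*}
To finish, choose $\theta$ small and then $\epsilon_0$ small.
\end{proof}

\section{Data With Maximizers}\label{sec:max}

By Theorem \ref{thm:known}(c), it is enough to prove Theorem \ref{thm:main} for a geometric datum. For $S\subset\{1,\dots,m\}$, let
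\begin{equation*}
E_S=\{x\in H:P_jx=x\text{ for }j\in S,\ P_jx=0\text{ for }j\notin S\}.
\end{equation*}
These subspaces are mutually orthogonal. If $E_S\ne0$, then $\sigma_S=1$, and the datum restricted to $E_S$ is H\"older's inequality. Let $E_*$ be the orthogonal complement of $\bigoplus_SE_S$. It is invariant under the $P_j$ and contains no common eigenvector.

We continue to write $P_j$ for $P_j\otimes I_d$. A \emph{model density} on $H\otimes\R^d$ is a product
\begin{equation*}
\mu=\gamma\otimes\bigotimes_{E_S\ne0}\mu_S,
\end{equation*}
where $\gamma$ is a compatible Gaussian on $E_*\otimes\R^d$ and each $\mu_S$ is an arbitrary probability density on $E_S\otimes\R^d$. Model densities satisfy \eqref{eq:compatible}, so the set $\cP_d$ of their tuples of marginals lies in $\cE_d$. (Valdimarsson's theorem says that the two sets are equal, but we will not use this.) In view of Lemma \ref{lem:basic}(b), Theorem \ref{thm:main} reduces to the following.

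\begin{proposition}\label{prop:geometric}
For a geometric datum, $\dist(\ff,\cP_d)^2\le C\delta(\ff)$, with $C$ independent of $d$.
\end{proposition}

We will remove the spaces $E_S$ one at a time. The next lemma prevents the remaining factors from depending on the variable which has been removed.

\begin{lemma}\label{lem:determine}
Suppose that $\sigma_S=1$ and $E_S=0$. There is a constant $C$, independent of $d$, such that all $\bg,\bg'\in\cP_d$ satisfy
\begin{equation*}
\dist(\bg,\bg')^2\le C\sum_{j\notin S}\h(g_j,g_j')^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mu,\mu'$ be the corresponding model densities. It suffices to bound the squared distance between each pair of their factors by the right side.

If $E_T\ne0$, then $T\ne S$ and $\sigma_T=\sigma_S$, so there is some $j\in T\setminus S$. Then $\mu_T,\mu_T'$ are marginals of $g_j,g_j'$, and $\h(\mu_T,\mu_T')\le\h(g_j,g_j')$.

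For the Gaussian factors, we may make $\gamma$ standard by an affine map whose linear part commutes with the $P_j$. Let $\gamma'$ have mean $z$ and covariance $\Sigma$. By Lemma \ref{lem:gap}, $\sum_{j\notin S}c_jP_j\ge c_0I$ on $E_*$ for some $c_0>0$. As $\Sigma$ commutes with the $P_j$,
\begin{equation*}
c_0\big(|z|^2+\|\Sigma-I\|_{HS}^2\big)\le\sum_{j\notin S}c_j\big(|P_jz|^2+\|P_j(\Sigma-I)P_j\|_{HS}^2\big).
\end{equation*}
Now apply \eqref{eq:hgauss} on both sides, noting that $P_{j*}\gamma,P_{j*}\gamma'$ are marginals of $g_j,g_j'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:geometric}]
We induct on the number of nonzero spaces $E_S$.

Suppose there are none. By Lemma \ref{lem:gap}, we can choose $\kappa>0$ so that \eqref{eq:gap} holds and $\sum_jc_jP_j\otimes P_j$ has no eigenvalue in $(1-\kappa,1)$. The spectra involved do not depend on $d$. Let $\dist(\ff,\cP_d)\le\epsilon_0$, with $\epsilon_0$ small. The terms of a minimizing sequence are eventually within $3\epsilon_0$ of one another, so by \eqref{eq:hgauss} a subsequence converges to a nearest point $\bg\in\cP_d$. If $\bg$ comes from the Gaussian with mean $z$ and covariance $\Sigma$, the change of variables $x\mapsto\Sigma^{-1/2}(x-z)$ makes $\bg$ standard. It preserves $\delta$, $\dist$, and $\cP_d$. Case (B) of Proposition \ref{prop:local} gives $\delta(\ff)\ge c\dist(\ff,\cP_d)^2$, and Proposition \ref{prop:reduce} extends this to all inputs.

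Now suppose $E_S\ne0$, and assume as we may that $\delta=\delta(\ff)\le1/2$. Apply \eqref{eq:fubini} to the critical subspace $E_S^\perp\otimes\R^d$, so that $w$ ranges over $E_S\otimes\R^d$. Here $N_j=0$. For $j\in S$, $f_j^w$ is the conditional density of $f_j$ given $w$, and
\begin{equation}\label{eq:constant}
f_j^w=f_j\qquad(j\notin S).
\end{equation}
Put $\mu_S=\nu_{\bar\ff}$. By Lemma \ref{lem:basic}(a), $\h(\bar f_j,\mu_S)^2\le C\delta$ for $j\in S$.

Let $\cP_d'$ be the set of model tuples for the restricted datum, and let $e(w)=\dist(\ff^w,\cP_d')$. By induction, $\int e^2\mu_S\le C\delta$. Choose $w_0$ with $e(w_0)^2\le\int e^2\mu_S$. Given $\tau>0$, choose $\bg\in\cP_d'$ within $e(w_0)+\tau$ of $\ff^{w_0}$. For any other $w$, there is some $\bg'\in\cP_d'$ within $e(w)+\tau$ of $\ff^w$. By \eqref{eq:constant}, $\h(g_j,g_j')\le C(e(w)+e(w_0)+\tau)$ for $j\notin S$. Lemma \ref{lem:determine} applies to the restricted datum, and so
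\begin{equation*}
\dist(\ff^w,\bg)\le C\big(e(w)+e(w_0)+\tau\big).
\end{equation*}

The input with components $\mu_S\otimes g_j$ for $j\in S$ and $g_j$ for $j\notin S$ belongs to $\cP_d$. For $j\in S$, the triangle inequality gives
\begin{equation*}
\h(f_j,\mu_S\otimes g_j)\le\h(\bar f_j,\mu_S)+\Big(\int\h(f_j^w,g_j)^2\mu_S(w)\,dw\Big)^{1/2}\le C(\sqrt\delta+\tau).
\end{equation*}
The same bound holds for $\h(f_j,g_j)$ when $j\notin S$. Let $\tau\to0$.
\end{proof}

\section{Data Which Need Not Have Maximizers}\label{sec:nomax}

Fix a composition series satisfying condition (i) of Theorem \ref{thm:gauss}. The datum induced on $V_i/V_{i-1}$ is simple, so it is equivalent to a geometric datum $(P_j^i,c_j)$. A common eigenvector of $P_1^i,\dots,P_m^i$ would span a critical line, which is impossible for a simple datum of dimension at least two. Therefore the projections
\begin{equation*}
P_j:=P_j^1\oplus\dots\oplus P_j^\ell
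\end{equation*}
have no common eigenvector either, and they satisfy \eqref{eq:gap}.

In \cite{ONeill}, the Heisenberg group is compared with Euclidean space, to which it converges in coordinates adapted to a maximizing sequence. For us, the limiting object is the datum $(P_j,c_j)$. In the next proposition and its proof, $o(1)$ denotes a quantity which tends to $0$ with $\delta(\bg)$, uniformly in $d$. Operators are measured in operator norm.

\begin{proposition}\label{prop:limit}
Assume (i), and let $\bg$ be a Gaussian input for $\bB^{(d)}$. There is a linear isometry $U$ such that $Q_j(\bg)=U(P_j\otimes I_d)U^{-1}+o(1)$ for all $j$.
\end{proposition}

\begin{proof}
We begin with two observations. By \eqref{eq:hgauss}, if two Gaussians are at distance $o(1)$, their inverse covariances agree as quadratic forms up to a factor $1+o(1)$. Changing the inner product by such a factor changes the projections $Q_j$ by $o(1)$, after a common isometry. Next, in coordinates where $M=I$, the covariance of $B_{j*}\nu_\bg$ is $B_jB_j^*$, and $Q_j=B_j^*(B_jB_j^*)^{-1}B_j$. Comparing with $I=\sum_jc_jB_j^*A_jB_j$ and using Lemma \ref{lem:basic}(a), we get
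\begin{equation}\label{eq:almost}
\sum_jc_jQ_j=I+o(1).
\end{equation}

We induct on $\ell$. If $\ell=1$, we may assume the datum is $(P_j,c_j)$. By Proposition \ref{prop:geometric}, $\bg$ is within $o(1)$ of the marginals of a compatible Gaussian. For the latter input, the projections are isometrically equivalent to the $P_j\otimes I_d$. The claim follows from the first observation.

Let $\ell>1$ and $V=V_1\otimes\R^d$. Write $K_j$ for the kernel of $B_j\otimes I_d$, and take all orthogonal complements with respect to $M$. Let $Q_j'$ be the projection onto the complement of $V\cap K_j$ in $V$, and let $Q_j''$ be the projection onto $(V+K_j)^\perp$.

By \eqref{eq:fubini}, some slice $\bg^w$ has deficit $o(1)$. It is a Gaussian input whose associated inner product is the restriction of $M$ to $V$, so its projections are the $Q_j'$. The quotient input $\bar\bg$ also has deficit $o(1)$. By the remark following \eqref{eq:fubini}, $\nu_{\bar\bg}$ is within $o(1)$ of the marginal of $\nu_\bg$. So, after an isometry, the projections of $\bar\bg$ are $Q_j''+o(1)$. By induction, it remains to prove that $Q_j=Q_j'+Q_j''+o(1)$.

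Let $\Pi$ be the projection onto $V$. The operator $\Pi Q_j\Pi$ is a positive contraction which vanishes on $V^\perp$ and on $V\cap K_j$. Hence $Q_j'-\Pi Q_j\Pi\ge0$. By \eqref{eq:almost} for $\bg$ and for $\bg^w$,
\begin{equation*}
\sum_jc_j(Q_j'-\Pi Q_j\Pi)=o(1),
\end{equation*}
and so each summand is $o(1)$. This means that $Q_j$ moves every unit vector in the range of $Q_j'$ by $o(1)$. It maps that range onto $Q_jV=K_j^\perp\cap(V+K_j)$, which is the range of the projection $Q_j-Q_j''$. Thus $Q_j-Q_j''=Q_j'+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Assume (i). By Proposition \ref{prop:limit}, there are $\kappa,\delta_0>0$, independent of $d$, such that \eqref{eq:gap} holds for all $\bg\in\cG_d$ with $\delta(\bg)\le\delta_0$. Suppose $\epsilon=\dist(\ff,\cG_d)$ is small. As before, \eqref{eq:hgauss} shows that there is a nearest point $\bg$. Either $\delta(\ff)\ge\epsilon^2$, or Lemma \ref{lem:basic}(b) gives $\delta(\bg)\le C\epsilon^2\le\delta_0$ and case (A) of Proposition \ref{prop:local} applies. In both cases $\delta(\ff)\ge c\epsilon^2$. By Theorem \ref{thm:known}(a) and Proposition \ref{prop:reduce}, $\dist(\ff,\cG_d)^2\le C\delta(\ff)$ for every input. Both inequalities in (iii) now follow from Lemma \ref{lem:basic}(b).

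Clearly (iii) implies (ii). It remains to show that (ii) fails when some $V_i/V_{i-1}$ is a line. Given a critical subspace $V$, an input $\bu$ for the restricted datum, and an input $\bar\ff$ for the quotient, consider the input with components $u_j\otimes\bar f_j^{\,t}$. Its slices are $u_j(\cdot+N_jw)$, and the density of $w$ in \eqref{eq:fubini} concentrates at the origin as $t\to0$. By continuity of translation and Lemma \ref{lem:basic}(b), its deficit has limit superior at most $\delta(\bar\ff)+C\delta(\bu)$.

The datum on the line $V_i/V_{i-1}$ is H\"older's inequality, which has a maximizer made of uniform densities on intervals. Use the preceding construction to combine this maximizer with a near-maximizer on $V_{i-1}$, and then with one on $H/V_i$. We obtain inputs of arbitrarily small deficit in which some $f_j$ has a uniform one-dimensional marginal. Marginals of Gaussians are Gaussian, so these inputs stay a fixed distance from $\cG_1$.
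\end{proof}

\section{Further Forms of the Result}\label{sec:variants}

We first give an estimate which holds for every datum. Fix a composition series and an input $\ff$ for $\bB^{(d)}$ with $\delta(\ff)<1$. Let $\ff^{(i)}$ be its marginal input on $(H/V_i)\otimes\R^d$, and let $\nu^{(i)}$ be the probability measure with density $\nu_{\ff^{(i)}}$. (For $i=\ell$ this is a point mass.) Let $\ff^{i,w}$ be the slices of $\ff^{(i-1)}$ along $(V_i/V_{i-1})\otimes\R^d$, and let $\cE_d^i$ be the set of maximizers for the datum on that space.

\begin{theorem}\label{thm:all}
For any datum, with implied constants independent of $d$ and $\ff$,
\begin{equation*}
\delta(\ff)\asymp\sum_{i=1}^\ell\int\dist(\ff^{i,w},\cE_d^i)^2\,d\nu^{(i)}(w).
\end{equation*}
\end{theorem}

\begin{proof}
Let $\delta_i=\int\delta(\ff^{i,w})\,d\nu^{(i)}$. Iterating \eqref{eq:fubini} gives $1-\delta(\ff)=\prod_i(1-\delta_i)$, so $\max_i\delta_i\le\delta(\ff)\le\sum_i\delta_i$. The datum on each $V_i/V_{i-1}$ is simple, so Theorem \ref{thm:main} applies to it.
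\end{proof}

Next we return to the norms used in Theorem \ref{thm:Christ}.

\begin{corollary}\label{cor:Lp}
Suppose that $\bB$ has a maximizer and that $p_j=1/c_j\ge1$. There is a constant $c>0$, independent of $d$, such that all nonnegative $F_j$ with $\|F_j\|_{p_j}=1$ satisfy
\begin{equation*}
\int\prod_jF_j\big((B_j\otimes I_d)x\big)\,dx\le\BL(\bB)^d\Big(1-c\inf_G\sum_j\|F_j-G_j\|_{p_j}^{\max\{2,p_j\}}\Big),
\end{equation*}
where $G$ ranges over the normalized maximizing tuples.
\end{corollary}

\begin{proof}
Let $u,v\ge0$ be unit vectors in $L^2$. If $p\ge2$, then $|u^{2/p}-v^{2/p}|^p\le|u-v|^2$. If $p\le2$, then $|u^{2/p}-v^{2/p}|\le2|u-v|(u+v)^{2/p-1}$, so H\"older's inequality gives $\|u^{2/p}-v^{2/p}\|_p\le4\|u-v\|_2$. Apply Theorem \ref{thm:main} to $f_j=F_j^{p_j}$.
\end{proof}

When all maximizers are Gaussian and $H_j\ne0$, the power $\max\{2,p_j\}$ is optimal. A smooth, compactly supported perturbation of $G_j$ of amplitude $s$ has deficit $O(s^2)$ by Lemma \ref{lem:basic}(b), and lies at distance comparable to $s$ from the Gaussians. Deleting a ball of mass $s$ from $G_j^{p_j}$ gives deficit $O(s)$ and distance comparable to $s^{1/p_j}$.

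Lastly, \eqref{eq:BL} is equivalent to a subadditivity inequality for the entropy $\cH(X)=-\int\rho\log\rho$ of a random vector with density $\rho$ \cite{CC}. That inequality is stable as well.

\begin{corollary}\label{cor:entropy}
For each geometric datum there is a constant $c>0$ with the following property. Let $d\ge1$, and let $X$ be a random vector in $H\otimes\R^d$ with density $\rho$, such that $X$ and all the $P_jX$ have finite entropy. Then
\begin{equation*}
\sum_jc_j\cH(P_jX)-\cH(X)\ge c\inf_\mu\h(\rho,\mu)^2,
\end{equation*}
where $\mu$ ranges over the model densities of Section \ref{sec:max}.
\end{corollary}

\begin{proof}
Let $f_j=P_{j*}\rho$. The left side equals $D(\rho\|\nu_\ff)-\log\Lambda(\ff)$, which is at least $\h(\rho,\nu_\ff)^2+\delta(\ff)$. We may assume it is small. By Proposition \ref{prop:geometric}, it suffices to show that $\h(\nu_\ff,\mu)\le C\epsilon$ whenever $\mu$ is a model density whose marginals $\bg$ are at a small distance $\epsilon$ from $\ff$.

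Write $\sqrt{f_jg_j}=\alpha_ju_j$, where $u_j$ is a probability density and $\alpha_j=1-\frac12\h(f_j,g_j)^2$. Since $(f_jg_j)^{1/4}$ lies between $\sqrt{f_j}$ and $\sqrt{g_j}$, we have $\dist(\bu,\bg)\le2\epsilon$. By Lemma \ref{lem:basic}(b), $\Lambda(\bu)\ge1-C\epsilon^2$. Therefore $\int\sqrt{\nu_\ff\mu}\ge\Lambda(\bu)\prod_j\alpha_j^{c_j}\ge1-C\epsilon^2$, as required.
\end{proof}

For example, let $R_1,\dots,R_k$ be any orthogonal projections on $H$ with no common eigenvector. Apply Corollary \ref{cor:entropy} to the projections $R_i$ and $I-R_i$, each with exponent $1/k$. We find that the squared Hellinger distance from $X$ to the Gaussians is at most a constant, independent of $d$, times the sum of the mutual informations between $R_iX$ and $(I-R_i)X$. This is a quantitative characterization of Gaussians of the Kac--Bernstein and Darmois--Skitovich type.

\end{document}
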